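\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Perfect spatial strategies for non-local games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is $\Sigma^0_2$-complete to decide whether a finite non-local game has a perfect strategy on a tensor product of Hilbert spaces of unrestricted dimension. Hardness persists for games that have quantum value one and no perfect finite dimensional strategy. We exhibit a game that can be won with certainty using a state of infinite Schmidt rank, but not using any state of finite Schmidt rank. The proofs turn a classical question into a stochastic operator matrix, one of whose entries is forced to be an isometry that rescales the Schmidt coefficients of the shared state. As an application, we find a classical channel whose one-shot zero-error capacity is larger with infinite dimensional entanglement than with any finite dimensional entanglement.
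\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s_intro}

In a non-local game, two separated players receive questions from finite sets and return answers from finite sets. Certain combinations of questions and answers lose, and a strategy is \emph{perfect} if these never occur. Whether a perfect strategy exists depends on the model adopted for a bipartite quantum system. The usual models give a chain of correlation classes
\begin{equation}\label{eq_chain}
\cl C_{\rm q}\subseteq \cl C_{\rm qs}\subseteq \cl C_{\rm qa}\subseteq \cl C_{\rm qc}.
\end{equation}
The \emph{spatial} class $\cl C_{\rm qs}$ arises from local measurements on a unit vector in a tensor product of two Hilbert spaces, and $\cl C_{\rm q}$ is its finite dimensional part. They have the same closure $\cl C_{\rm qa}$ \cite{sw}. The class $\cl C_{\rm qc}$ arises from commuting measurements on a single space.

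All inclusions in (\ref{eq_chain}) are strict. For the second and the third, this is witnessed by games with a perfect strategy in the larger class only, due to Slofstra \cite{slo1} and to Ji, Natarajan, Vidick, Wright and Yuen \cite{jnvwy}, respectively. The first was shown to be strict by Coladangelo and Stark \cite{cs}. Their argument prescribes the values of a correlation, whereas the rules of a game can only prescribe its zeros. Earlier, Man\v{c}inska and Vidick \cite{mv} had found a game for which no finite amount of entanglement is enough, but its answer sets are infinite. To our knowledge, it has remained open whether a finite game can have a perfect strategy in $\cl C_{\rm qs}$ and none in $\cl C_{\rm q}$.

The spatial class is also the missing case in the corresponding decision problem. The existence of a perfect strategy is $\Sigma_1^0$-complete for $\cl C_{\rm q}$ \cite{jnvwy}, $\Pi_1^0$-complete for $\cl C_{\rm qc}$ \cite{slo2}, and $\Pi_2^0$-complete for $\cl C_{\rm qa}$ \cite{mny}. For $\cl C_{\rm qs}$, the best result we know of is the $\Sigma_1^0$-hardness that follows from \cite{jnvwy}. The standard constructions cannot go further. They use linear system games or synchronous games, and for these a perfect spatial strategy always yields a finite dimensional one, based on a maximally entangled state \cite{cm, kps}. Only recently did Lalonde \cite{lal} find a game that has a perfect finite dimensional strategy, but none with a maximally entangled state. See also the work of Man\v{c}inska \cite{man}, which compares maximally entangled with unrestricted assistance, in particular for zero-error communication.

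In this paper, we settle both questions. We prove that the existence of a perfect spatial strategy is $\Sigma_2^0$-complete, and give an explicit game whose perfect spatial strategies exist and all have infinite Schmidt rank.

The idea we start from is due to Todorov and Turowska \cite{tt}. They replace a family of measurements by a single \emph{stochastic operator matrix}, which accepts a quantum input, and they analyse it through the entries of a block operator isometry. We apply this to games whose questions are classical. Part of the game certifies that each player holds a matrix register. Any further measurement is then a stochastic operator matrix with that register as its input, and the rules can restrict its supports. The use of a certified register to supply quantum inputs is familiar from device-independent entanglement detection \cite{bsca}.

In Section \ref{s_som}, we find supports for which the stochastic operator matrix has one distinguished entry $V$. If two such matrices never produce the same main outcome, then $V$ is a partial isometry and
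\begin{equation}\label{eq_scal}
KV = \mu VK,
\end{equation}
where $K$ is the diagonal operator of Schmidt coefficients and $\mu$ is a constant of our choice. A self-similarity of the Schmidt coefficients also drives the argument of \cite{cs}, and \cite{lal} already shows that zeros alone can exclude a flat spectrum. What we gain is the operator $V$ itself, on which further relations can be imposed.

In Section \ref{s_games}, we convert finite systems of such relations into games (Theorem \ref{th_comp}). The register is certified by the magic square of Mermin and Peres \cite{mermin, peres}, in the setting of constraint system games \cite{cm}. The system with one isometry and $\mu < 1$ gives the separating game (Corollary \ref{c_inf}).

In Section \ref{s_compl}, we prove $\Sigma_2^0$-completeness (Theorem \ref{th_main}). The upper bound is a compactness argument. For the lower bound, commuting isometries carry the space-time diagram of a Turing machine, as in the classical tiling arguments \cite{berger}. The diagram is forced to branch until the machine has visited a given state for the last time, and the shared vector is normalisable precisely when the branching stops. The proof uses neither \cite{jnvwy} nor group theory. Section \ref{s_zero} contains the application to zero-error communication.

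\section{Preliminaries}\label{s_prel}

We write $\cl B(H)$ for the bounded operators on a Hilbert space $H$, and often identify a projection with its range. If $v\in\bb C^N$ and $T\in \cl B(H)$, then $v\otimes T : H\to \bb C^N\otimes H$ is the operator $\xi\mapsto v\otimes T\xi$, and $v^*\otimes T^*$ is its adjoint. A \emph{POVM} is a finite family of positive operators with sum $I$. It is a \emph{PVM} if its members are projections.

A \emph{game} $\cl G$ consists of disjoint finite sets $X$ and $Y$ of questions, a finite set of answers for each question, and a set of \emph{losing} quadruples $(x,y,a,b)$. Common answer sets can be arranged by adding answers that always lose. A \emph{spatial strategy} consists of a unit vector $\psi\in H_A\otimes H_B$ and POVM's $(E_{x,a})_a$ on $H_A$ and $(F_{y,b})_b$ on $H_B$. It is \emph{perfect} if the correlation
$$p(a,b|x,y) = \langle (E_{x,a}\otimes F_{y,b})\psi,\psi\rangle$$
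vanishes on all losing quadruples.

Call $(H,K)$ a \emph{Schmidt pair} if $H$ is a non-zero Hilbert space and $K$ is an injective positive Hilbert--Schmidt operator on $H$. Given a spatial strategy, write $\psi = \sum_i k_i\, e_i\otimes f_i$ with $k_i > 0$ and with $(e_i)$, $(f_i)$ orthonormal. Compress the POVM's to the closed spans of these families, identify $f_i$ with $e_i$, and transpose Bob's operators. With $K = {\rm diag}(k_i)$, we obtain
$$p(a,b|x,y) = \frac{\Tr(E_{x,a}KF_{y,b}K)}{\Tr(K^2)} = \frac{\|E_{x,a}^{1/2}KF_{y,b}^{1/2}\|_2^2}{\|K\|_2^2}.$$
Conversely, this formula defines a spatial correlation for every Schmidt pair and all POVM's on $H$. We speak of a strategy \emph{over} $(H,K)$, and note that $\dim H$ is the Schmidt rank of $\psi$. The strategy is perfect if and only if
\begin{equation}\label{eq_perf}
E_{x,a}KF_{y,b} = 0 \ \mbox{ for all losing } (x,y,a,b).
\end{equation}
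If (\ref{eq_perf}) holds for a non-zero positive Hilbert--Schmidt operator $K$ that is not injective, it still holds after compressing to $(\ker K)^\perp$.

The following fact is standard (cf. \cite{cm, kps}).

\begin{lemma}\label{l_sync}
Let $(H,K)$ be a Schmidt pair, and let $(E_a)_a$ and $(F_a)_a$ be POVM's on $H$ with $E_aKF_b = 0$ whenever $a\neq b$. Then $E_a = F_a$ for all $a$, and $(E_a)_a$ is a PVM that commutes with $K$.
\end{lemma}

\begin{proof}
We have $E_aK = E_aKF_a = KF_a$, and so $KE_a = F_aK$. Thus $K^2E_a = KF_aK = E_aK^2$, and $E_a$ commutes with $K$. Injectivity of $K$ now gives $E_a = F_a$, and $E_aE_b = 0$ for $a\neq b$.
\end{proof}

A set of finite objects is in $\Sigma_2^0$ if membership of $e$ can be written as $\exists n\,\forall m\, Q(e,n,m)$ with $Q$ decidable. Completeness refers to computable many-one reductions. If $R_e$ is the $e$-th recursively enumerable set, then $\{e : R_e \mbox{ is finite}\}$ is $\Sigma_2^0$-complete \cite[Chapter IV]{soare}.

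\section{Stochastic operator matrices with prescribed supports}\label{s_som}

A POVM $(E_t)_t$ on $\bb C^N\otimes H$ is the same thing as a stochastic operator matrix $\sum_t E_t\otimes e_te_t^*$ in the sense of \cite{tt}, with input space $\bb C^N$ and diagonal in the output index. Every such matrix factors through a block operator isometry \cite[Theorem 3.1]{tt}. We describe supports that determine most of the entries of this isometry.

Fix $\mu > 0$ and unit vectors $z$, $u_a$, $w_a$ in $\bb C^N$, $a\in\bb Z_3$, such that
\begin{equation}\label{eq_vec}
\sum_{a} u_a = \sum_a w_a = 0, \quad z\perp u_a, \quad z\perp w_a, \quad \langle w_a,u_a\rangle = \frac{\mu}{2}.
\end{equation}
Then $\langle u_a,u_b\rangle = -1/2$ for $a\neq b$. Hence the $u_a$ span a plane, whose projection is $\Pi = \frac23\sum_a u_au_a^*$, and the three matrices $u_au_a^*$ are linearly independent. The same holds for the $w_a$.

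\begin{definition}\label{d_ad}
Let $d$ be a projection on $H$. A POVM $(E_t)_{t\in\bb Z_3\cup\{\bot\}}$ on $\bb C^N\otimes H$ is \emph{$(u,d)$-adapted} if, for each $a\in\bb Z_3$, the subspace
$$(u_a\otimes dH) + (z\otimes H)$$
contains the range of $E_a$ and is annihilated by $E_\bot$. We define $(w,d)$-adapted POVM's similarly.
\end{definition}

\begin{lemma}\label{l_ad}
The following are equivalent for a family $(E_t)_{t\in\bb Z_3\cup\{\bot\}}$ with sum $I$:
\begin{itemize}
\item[(i)] it is a $(u,d)$-adapted POVM;
\item[(ii)] there exist $V = Vd\in\cl B(H)$ and positive operators $\epsilon_a$ with $\sum_a\epsilon_a = I - VV^*$ such that, for $a\in\bb Z_3$,
\begin{equation}\label{eq_J}
E_a = J_aJ_a^* + zz^*\otimes\epsilon_a, \quad \mbox{where } J_a = \sqrt{\tfrac23}\,u_a\otimes d + \sqrt{\tfrac13}\,z\otimes V.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i)$\Rightarrow$(ii) The support conditions imply that
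\begin{equation}\label{eq_sum}
E_0 + E_1 + E_2 = \Pi\otimes d + zz^*\otimes I,
\end{equation}
and that
$$E_a = u_au_a^*\otimes\alpha_a + zu_a^*\otimes\gamma_a + u_az^*\otimes\gamma_a^* + zz^*\otimes\beta_a$$
for some operators $\alpha_a$, $\beta_a$ and $\gamma_a = \gamma_ad$. Compare the blocks in (\ref{eq_sum}). Linear independence of the $u_au_a^*$ gives $\alpha_a = \frac23 d$. Next, $\sum_a u_a^*\otimes\gamma_a = 0$. Up to a scalar, the only linear relation among the $u_a$ is the one in (\ref{eq_vec}), so the $\gamma_a$ coincide. Write their common value as $\frac{\sqrt2}{3}V$, and set $\epsilon_a = \beta_a - \frac13VV^*$. Then (\ref{eq_J}) holds and $\sum_a\epsilon_a = I - VV^*$.

For $\xi\in H$, the vector $\zeta = z\otimes\xi - 2^{-1/2}u_a\otimes V^*\xi$ satisfies $J_a^*\zeta = 0$. Hence $\langle\epsilon_a\xi,\xi\rangle = \langle E_a\zeta,\zeta\rangle\geq 0$.

(ii)$\Rightarrow$(i) The operators $E_a$ are positive and have the required ranges. Summing (\ref{eq_J}) gives (\ref{eq_sum}), so $E_\bot$ is the complementary projection.
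\end{proof}

We call $V$ the \emph{corner} of the POVM. It is determined by
\begin{equation}\label{eq_corner}
(z^*\otimes I)E_a(u_a\otimes I) = \tfrac{\sqrt2}{3}V.
\end{equation}

\begin{theorem}\label{th_gad}
Let $(H,K)$ be a Schmidt pair, $d$ be a projection commuting with $K$, and $V,W\in\cl B(H)$. The following are equivalent:
\begin{itemize}
\item[(i)] there exist a $(u,d)$-adapted POVM $E$ with corner $V$ and a $(w,d)$-adapted POVM $F$ with corner $-W$ such that
$$E_a(I\otimes K)F_a = 0, \quad a\in\bb Z_3;$$
\item[(ii)] $V = W$, $V^*V = d$ and $KV = \mu VK$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $E$ and $F$ are adapted, with corners $V$ and $-W$. Write $E_a$ as in (\ref{eq_J}), and
$$F_a = J_a'J_a'^* + zz^*\otimes\epsilon_a', \quad J_a' = \sqrt{\tfrac23}\,w_a\otimes d - \sqrt{\tfrac13}\,z\otimes W.$$
Thus $E_a = RR^*$ and $F_a = R'R'^*$ for the rows $R = (J_a, \ z\otimes\epsilon_a^{1/2})$ and $R' = (J_a', \ z\otimes\epsilon_a'^{1/2})$. The equation $E_a(I\otimes K)F_a = 0$ is equivalent to $R^*(I\otimes K)R' = 0$. By (\ref{eq_vec}), the four entries of the latter equation amount to
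\begin{equation}\label{eq_four}
V^*KW = \mu Kd, \quad \epsilon_aKW = 0, \quad V^*K\epsilon_a' = 0, \quad \epsilon_aK\epsilon_a' = 0.
\end{equation}

(i)$\Rightarrow$(ii) Sum the second and the third equation in (\ref{eq_four}) over $a$, and use the first. This gives
$$KW = VV^*KW = \mu VK, \qquad V^*K = V^*KWW^* = \mu KW^*.$$
Thus $KV = \mu WK$, and $D = V-W$ satisfies $KD = -\mu DK$. In an eigenbasis of $K$, this reads $(k_i + \mu k_j)D_{ij} = 0$. Hence $V = W$ and $KV = \mu VK$. Finally, $\mu V^*VK = V^*KV = \mu dK$, and $K$ has dense range, so $V^*V = d$.

(ii)$\Rightarrow$(i) Let $\epsilon_0 = \epsilon_1' = I - VV^*$, and let the other $\epsilon_a$ and $\epsilon_a'$ be zero. Lemma \ref{l_ad} provides adapted POVM's. They satisfy (\ref{eq_four}), because $V^*KV = \mu Kd$ and $(I - VV^*)KV = \mu(I-VV^*)VK = 0$.
\end{proof}

\section{From operator relations to non-local games}\label{s_games}

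In this section, we show that the hypotheses of Theorem \ref{th_gad}, together with further relations on $V$, can be enforced by the rules of a game.

\subsection{Constraint systems}

A \emph{constraint system} $\fr C$ consists of
\begin{itemize}
\item finitely many variables, each with a finite set of values;
\item a family of sets of variables, called \emph{contexts}, that covers all variables;
\item for each context, a set of \emph{allowed} assignments of values to its variables.
\end{itemize}
A \emph{solution} over a Schmidt pair $(H,K)$ associates with each variable a PVM that commutes with $K$. The PVM's in a common context must commute, and their joint spectral projection must vanish at every assignment that is not allowed.

An \emph{event} is a set of assignments of one context. In a solution, it determines a projection, which we denote by the same symbol. Thus $0$ and $I$ are events, and if $p$ is an event then so is $I-p$.

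In the game $\cl G(\fr C)$, each player is asked a context and answers with an assignment. The players lose if one of the assignments is not allowed, or if they disagree on a common variable.

\begin{lemma}\label{l_cs}
A strategy for $\cl G(\fr C)$ over $(H,K)$ is perfect if and only if both players measure the joint spectral projections of the same solution of $\fr C$ over $(H,K)$.
\end{lemma}

\begin{proof}
Let the strategy be perfect. By Lemma \ref{l_sync}, the two POVM's of a context coincide, and form a PVM that commutes with $K$. By (\ref{eq_perf}), this PVM vanishes at the assignments that are not allowed. If $(p_a)_a$ and $(p_a')_a$ are the marginals of one variable in two contexts, then $p_ap_b' = 0$ for $a\neq b$, and hence $p_a = p_ap_a' = p_a'$. The marginals therefore form a solution. The converse follows directly from (\ref{eq_perf}).
\end{proof}

\subsection{Registers}

Let $k\geq 2$, and index the canonical basis of $\bb C^{2^k}$ by $\bb F_2^k$. Set $\sX^ae_c = e_{c+a}$ and $\sZ^be_c = (-1)^{b\cdot c}e_c$, and write $\sX_i$ and $\sZ_i$ for the corresponding operators on the $i$-th qubit. Let
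$$\cl P_k = \{\pm\sX^a\sZ^b : a,b\in\bb F_2^k, \ a\cdot b = 0\}.$$

For a constraint system $\fr C$, we define a system $\fr C^{(k)}$ by adding a variable with values $\pm1$ for each $g\in\cl P_k$. Its contexts are the sets $D\cup C$, where $C$ is a context of $\fr C$ and $D\subseteq\cl P_k$ is an abelian group containing $-I$. An assignment is allowed if it is allowed on $C$, and its restriction to $D$ is a character taking the value $-1$ at $-I$.

\begin{lemma}\label{l_reg}
Up to unitary equivalence, the solutions of $\fr C^{(k)}$ are precisely the following. The Schmidt pair is $(\bb C^{2^k}\otimes H, I\otimes K)$, the variable $g\in\cl P_k$ has the spectral projections of $g\otimes I$, and the other variables have the form $I\otimes p$ for a solution of $\fr C$ over $(H,K)$.
\end{lemma}

\begin{proof}
These are clearly solutions. In an arbitrary solution, let $\pi(g)$ be the self-adjoint unitary associated with $g$. Then $\pi(-I) = -I$, and $\pi(gh) = \pi(g)\pi(h)$ whenever $g,h\in\cl P_k$ commute. Given $i$, choose $j\neq i$. Each side of
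$$(\sX_j\sX_i)(\sZ_j\sZ_i) = -(\sX_j\sZ_i)(\sZ_j\sX_i)$$
is, up to sign, a product of two commuting elements of $\cl P_k$. Applying $\pi$ and cancelling $\pi(\sX_j)\pi(\sZ_j)$, we see that $\pi(\sX_i)$ and $\pi(\sZ_i)$ anticommute. All other pairs of these generators commute.

We may thus assume that the space is $\bb C^{2^k}\otimes H$, with $\pi(\sX_i) = \sX_i\otimes I$ and $\pi(\sZ_i) = \sZ_i\otimes I$. Since $\sX^a$ and $\sZ^b$ commute when $a\cdot b = 0$, we have $\pi(g) = g\otimes I$ for all $g\in\cl P_k$. The remaining operators commute with $M_{2^k}\otimes I$, and so have the stated form.
\end{proof}

Call a vector in $\bb C^{2^k} = \bb C^4\otimes(\bb C^2)^{\otimes(k-2)}$ \emph{admissible} if it is an elementary tensor, each of whose factors has the form $e_i$ or $(e_i\pm e_j)/\sqrt2$ with $i\neq j$. Such a vector $v$ spans a joint eigenspace of a commuting subset of $\cl P_k$. Indeed, for $(e_i\pm e_j)/\sqrt2\in\bb C^4$ one uses $\sX^{i+j}$ and $\sZ^b$, where $b\neq 0$ and $b\cdot(i+j) = 0$, and the other factors are clear. Consequently, $vv^*\otimes p$ is an event of $\fr C^{(k)}$ whenever $p$ is an event of $\fr C$.

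We now choose the vectors (\ref{eq_vec}) in $\bb C^{32} = \bb C^4\otimes(\bb C^2)^{\otimes 3}$. Label the basis of $\bb C^4$ as $e_0,e_1,e_2,e_3$, and set
$$t_a = \frac{e_a - e_{a+1}}{\sqrt2}, \qquad \eta_r = \Big(\frac{e_0+e_1}{\sqrt2}\Big)^{\otimes r}\otimes e_0^{\otimes(3-r)},$$
where $a$ and $a+1$ are taken in $\bb Z_3$. The vectors
\begin{equation}\label{eq_choice}
u_a = t_a\otimes\eta_0, \quad w_a = t_a\otimes\eta_r, \quad z = e_3\otimes\eta_0
\end{equation}
satisfy (\ref{eq_vec}) with $\mu = 2^{1-r/2}$. We use $r = 1$ for $\mu = 2^{1/2}$, and $r = 3$ for $\mu = 2^{-1/2}$. Each of the pairs $\{u_a,z\}$ and $\{w_a,z\}$ is contained in an orthonormal basis of admissible vectors. To see this, start with the basis $(e_a\pm e_{a+1})/\sqrt2$, $e_{a+2}$, $e_3$ of $\bb C^4$, and tensor each of its members with a suitable product basis.

\subsection{Weighted systems}

\begin{definition}\label{d_ws}
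A \emph{weighted system} $\fr S$ consists of a constraint system $\fr C$ and finitely many symbols. Each symbol $V$ has a weight $\mu_V\in\{2^{-1/2},2^{1/2}\}$, an event $d_V$, and a non-empty finite list of pairs $(p,q)$ of events, such that $d_V = I$ or $p = 0$.

A \emph{solution} of $\fr S$ over $(H,K)$ is a solution of $\fr C$ over $(H,K)$, together with an operator $V\in\cl B(H)$ for each symbol, such that
$$V^*V = d_V, \qquad KV = \mu_VVK, \qquad qVp = 0 \ \mbox{ for all listed } (p,q).$$
\end{definition}

We write $Vp\subseteq q$ for the relation given by the pair $(p,I-q)$. If we state no relations for a symbol, its list consists of $(0,0)$.

\begin{theorem}\label{th_comp}
From a weighted system $\fr S$ one can compute a game $\cl G(\fr S)$ such that the following are equivalent for every Schmidt pair $(\cl H,\cl K)$:
\begin{itemize}
\item[(i)] $\cl G(\fr S)$ has a perfect strategy over $(\cl H,\cl K)$;
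\item[(ii)] $(\cl H,\cl K)$ is unitarily equivalent to $(\bb C^{32}\otimes H, I\otimes K)$, for a Schmidt pair $(H,K)$ over which $\fr S$ has a solution.
\end{itemize}
\end{theorem}

\begin{proof}
Start with the game $\cl G(\fr C^{(5)})$. For each symbol $V$, write $d = d_V$, take the vectors (\ref{eq_choice}) with $\mu = \mu_V$, and add the following questions.

Bob has one new question $V$, with answers in $\bb Z_3\cup\{\bot\}$. Alice has a new question $(V,p,q)$ for each listed pair, with answers in $(\bb Z_3\times\{1,2\})\cup\{\bot\}$. We attach a subspace to each new answer:
\begin{align*}
\mbox{Bob's } a &: \ (w_a\otimes dH) + (z\otimes H),\\
\mbox{Alice's } (a,1) &: \ (u_a\otimes pH) + (z\otimes(I-q)H),\\
\mbox{Alice's } (a,2) &: \ (u_a\otimes(d-p)H) + (z\otimes H).
\end{align*}
To the answer $\bot$ we attach the orthogonal complement of all the subspaces attached to the other answers of the same question.

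Note that $d-p$ is an event. By the remark after (\ref{eq_choice}), the orthogonal complement of each attached subspace is spanned by finitely many events of the form $vv^*\otimes e$, with $v$ admissible and $e$ an event of $\fr C$. These can be listed without reference to a solution, and we call them the \emph{tests} of the answer. For example, the tests of $(a,1)$ are $u_au_a^*\otimes(I-p)$, $zz^*\otimes q$, and $vv^*\otimes I$ for the admissible $v$ orthogonal to $u_a$ and $z$.

The new losing quadruples are of two kinds.
\begin{itemize}
\item[(a)] One player gives an answer to a new question. The other is asked the context of one of its tests, and gives an assignment that belongs to the test.
\item[(b)] Alice answers $(a,1)$ or $(a,2)$ to a question $(V,p,q)$, and Bob answers the same $a\in\bb Z_3$ to the question $V$.
\end{itemize}

(i)$\Rightarrow$(ii) By Lemmas \ref{l_cs} and \ref{l_reg}, we may assume that $(\cl H,\cl K) = (\bb C^{32}\otimes H,I\otimes K)$, and that the old questions are answered according to a solution of $\fr C$ over $(H,K)$. All events commute with $\cl K$, which is injective and has dense range. Thus (\ref{eq_perf}) holds for rule (a) precisely when the operator of each new answer annihilates its tests, that is, has range in the attached subspace.

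Fix a symbol $V$. Bob's POVM $F$ is then $(w,d)$-adapted. For each question $(V,p,q)$ of Alice, the operators $E_a = E_{a,1} + E_{a,2}$ and $E_\bot$ form a $(u,d)$-adapted POVM. By rule (b), we have $E_a\cl KF_a = 0$. Theorem \ref{th_gad} shows that the corner of $E$ is the negative of the corner of $F$, so it does not depend on $(p,q)$. Denoting it by $V$, we also obtain $V^*V = d$ and $KV = \mu VK$. By (\ref{eq_corner}),
$$\tfrac{\sqrt2}{3}\,qVp = (z^*\otimes q)(E_{a,1} + E_{a,2})(u_a\otimes p).$$
This vanishes, since $(z^*\otimes q)E_{a,1} = 0$ and $E_{a,2}(u_a\otimes p) = 0$.

(ii)$\Rightarrow$(i) Answer the old questions as in Lemmas \ref{l_cs} and \ref{l_reg}. For each symbol, take the POVM's $E$ and $F$ given by Theorem \ref{th_gad}. Bob measures $F$. On the question $(V,p,q)$, Alice measures $E_\bot$ together with
$$E_{a,1} = J_apJ_a^*, \qquad E_{a,2} = J_a(I-p)J_a^* + zz^*\otimes\epsilon_a.$$
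Since $qVp = 0$, all ranges lie in the attached subspaces, so rule (a) is respected. Since $0\leq E_{a,i}\leq E_a$ and $E_a\cl KF_a = 0$, so is rule (b).
\end{proof}

\begin{corollary}\label{c_inf}
There exists a game that has a perfect spatial strategy and no perfect strategy with a state of finite Schmidt rank. It can be won with certainty using five maximally entangled pairs of qubits and the state $\sum_{j\geq0}2^{-(j+1)/2}e_j\otimes e_j$.
\end{corollary}

\begin{proof}
Let $\fr S$ have one variable with a single value, and one symbol $V$ with $d_V = I$ and $\mu_V = 2^{-1/2}$. The unilateral shift on $\ell^2$ is a solution for $K = {\rm diag}(2^{-j/2})$. In any solution, if $k$ is an eigenvalue of $K$ then so is $2^{-1/2}k$, and hence $H$ is infinite dimensional. Now apply Theorem \ref{th_comp}.
\end{proof}

\noindent{\bf Remark. } The state in Corollary \ref{c_inf} has entanglement entropy of only seven bits. It is its Schmidt rank that must be infinite.

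\section{The complexity of perfect spatial strategies}\label{s_compl}

\subsection{The upper bound}

\begin{proposition}\label{p_up}
Let $\cl G$ be a game and $n\in\bb N$. The following are equivalent:
\begin{itemize}
\item[(i)] $\cl G$ has a perfect strategy over a Schmidt pair $(H,K)$ for which $\Tr(K^2)\leq n\|K\|^2$;
\item[(ii)] for every $m\in\bb N$, there exist POVM's in $M_m$ and a matrix $K_m = {\rm diag}(k_1,\dots,k_m)$, with $1 = k_1\geq\dots\geq k_m\geq0$ and $\sum_ik_i^2\leq n$, such that
$$\|E_{x,a}K_mF_{y,b}\|^2\leq n/m \ \mbox{ for all losing } (x,y,a,b).$$
\end{itemize}
Consequently, the set of games with a perfect spatial strategy is in $\Sigma_2^0$.
\end{proposition}

\begin{proof}
(i)$\Rightarrow$(ii) Normalise so that $\|K\| = 1$. Adding a zero summand to $K$ if necessary, assume that $H = \ell^2$ and that $K$ is diagonal with non-increasing entries $k_i$. Then $k_i^2\leq n/i$. Let $P$ be the projection onto the first $m$ coordinates. For a losing quadruple, (\ref{eq_perf}) gives
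$$(PE_{x,a}P)(KP)(PF_{y,b}P) = PE_{x,a}(KP-K)F_{y,b}P,$$
and this operator has norm at most $k_{m+1}\leq\sqrt{n/m}$.

(ii)$\Rightarrow$(i) Extend all matrices by zero to operators $K_m$, $E^{(m)}_{x,a}$ and $F^{(m)}_{y,b}$ on $\ell^2$. Pass to a subsequence along which they converge in the weak operator topology, to $K$, $E_{x,a}$ and $F_{y,b}$. The latter two families are POVM's. The $i$-th entry of every $K_m$ is at most $\sqrt{n/i}$, so $K_m\to K$ in norm. In particular, $\|K\| = 1$, and $\Tr(K^2)\leq n$ by Fatou's Lemma.

As $K$ is compact, $K_mF^{(m)}_{y,b}\xi\to KF_{y,b}\xi$ in norm for every $\xi$. Therefore
$$\big\langle K_mF^{(m)}_{y,b}\xi,E^{(m)}_{x,a}\eta\big\rangle\to\langle E_{x,a}KF_{y,b}\xi,\eta\rangle, \quad \xi,\eta\in\ell^2,$$
and (\ref{eq_perf}) follows. It remains to compress to $(\ker K)^\perp$.

For fixed $n$ and $m$, the condition in (ii) is a first order sentence over the reals, and is decidable by Tarski's Theorem \cite{tarski}. Every perfect spatial strategy satisfies (i) for some $n$, which gives the last claim.
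\end{proof}

\subsection{Arrays}

Let $\Sigma$ be a finite alphabet with a subset of \emph{marked} letters, and let $\partial\notin\Sigma$. A function $f : (\Sigma\cup\{\partial\})^2\to\Sigma$ defines an array $\tau$ by
$$\tau(i,j) = f\big(\tau(i-1,j),\tau(i,j-1)\big), \quad i,j\geq0,$$
where $\tau(-1,j) = \tau(i,-1) = \partial$. The $j$-th \emph{row} is $(\tau(i,j))_{i\geq0}$. We need the following form of the usual simulation of Turing machines by cellular automata.

\begin{lemma}\label{l_arr}
Given $e$, one can compute $\Sigma$, its marked letters and $f$, so that $R_e$ is finite if and only if only finitely many rows of $\tau$ contain a marked letter.
\end{lemma}

\begin{proof}
Take a Turing machine that starts at cell $0$ of a blank two-sided tape, never halts, and enumerates $R_e$ without repetition. After finding each element, it returns to cell $0$ and enters a state $q_*$. It enters $q_*$ at no other time.

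Let $\Gamma$ consist of the tape letters and the pairs (state, tape letter), and let $\sigma_s(t)\in\Gamma$ describe cell $s$ at time $t$. Then $\sigma_s(t)$ is blank for $|s| > t$, and
$$\sigma_s(t+1) = g\big(\sigma_{s-1}(t),\sigma_s(t),\sigma_{s+1}(t)\big)$$
for a function $g$ computable from the machine. Let $\Sigma = \Gamma\sqcup\Gamma^2$, and mark the letters of $\Gamma$ that contain $q_*$. Set
$$f(\partial,\partial) = \sigma_0(0), \quad f(\sigma,\sigma') = (\sigma,\sigma'), \quad f\big((\sigma,\sigma'),(\sigma',\sigma'')\big) = g(\sigma,\sigma',\sigma'').$$
If exactly one argument of $f$ is $\partial$, read it as a blank or as a pair of blanks, according to the type of the other argument. The remaining values are arbitrary. By induction,
$$\tau(t+s,t-s) = \sigma_s(t), \qquad \tau(t+s+1,t-s) = \big(\sigma_s(t),\sigma_{s+1}(t)\big)$$
whenever the indices are non-negative. The marked letters thus occur exactly at the positions $(t,t)$ for which the state at time $t$ is $q_*$.
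\end{proof}

\subsection{The reduction}

Fix $\Sigma$ and $f$ as above. Let $\fr L$ be the constraint system with a single variable, the \emph{label}, whose values are
$$(\alpha,\beta,\gamma,\delta)\in(\Sigma\cup\{\partial\})^2\times\{0,1\}^2.$$
A value is allowed unless $f(\alpha,\beta)$ is marked and $\gamma = 0$. Informally, $\alpha$ and $\beta$ are the letters of the two predecessors of a position, $\gamma = 1$ says that a marked letter may still occur, and $\delta$ records a branch. We denote events of $\fr L$ by square brackets, and set $o = [\alpha = \beta = \partial]$.

The weighted system $\fr S_f$ is based on $\fr L^{(2)}$, with one more binary variable in a context of its own. Let $P$ be the event that this variable equals $1$. By Lemma \ref{l_reg}, solutions act on a Schmidt pair $(\bb C^4\otimes H,I\otimes K)$. Write the basis of $\bb C^4$ as $e_{ks}$, where $k,s\in\{0,1\}$, and let $L$ be the event
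$$L = {\rm span}\{e_{00}+e_{01}, \ e_{10}+e_{11}\}\otimes H,$$
which is an eigenspace of $\sX_2\otimes I$.

There are two symbols. The symbol $U$ has weight $2^{1/2}$, the event $d_U = e_{00}e_{00}^*\otimes(I-o)$, and no relations. The symbol $V$ has weight $2^{-1/2}$ and $d_V = I$. Its first relations are
\begin{equation}\label{eq_R1}
\begin{gathered}
V(e_{ks}\otimes H)\subseteq e_{k,1-s}\otimes H, \quad k,s\in\{0,1\},\\
V\big((e_{00}+e_{10})\otimes H\big)\subseteq(e_{01}+e_{11})\otimes H.
\end{gathered}
\end{equation}
They say that there are isometries $S$, $T_0$ and $T_1$ on $H$ such that
\begin{equation}\label{eq_ST}
V(e_{k0}\otimes\xi) = e_{k1}\otimes S\xi, \qquad V(e_{k1}\otimes\xi) = e_{k0}\otimes T_k\xi.
\end{equation}
The weight condition on $V$ means that $KS = 2^{-1/2}SK$ and $KT_k = 2^{-1/2}T_kK$.

Next we impose
\begin{equation}\label{eq_R2}
VL\subseteq P, \qquad VP\subseteq L.
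\end{equation}
These imply that $V^2L\subseteq L$. Since
$$V^2\big((e_{k0}+e_{k1})\otimes\xi\big) = e_{k0}\otimes T_kS\xi + e_{k1}\otimes ST_k\xi,$$
the latter inclusion is equivalent to $ST_k = T_kS$, $k = 0,1$. Conversely, if these commutation relations hold, we can take for $P$ the projection onto $VL$. It commutes with $I\otimes K$, because $VL$ is invariant under $I\otimes K$.

Finally, for $\sigma\in\Sigma$ and $k\in\{0,1\}$, we impose
\begin{align}
S[f(\alpha,\beta) = \sigma]&\subseteq[\alpha = \sigma], & T_k[f(\alpha,\beta) = \sigma]&\subseteq[\beta = \sigma], \label{eq_R3}\\
S[\beta = \partial]&\subseteq[\beta = \partial], & T_k[\alpha = \partial]&\subseteq[\alpha = \partial], \label{eq_R4}\\
S[\gamma = 0]&\subseteq[\gamma = 0], & T_k[\gamma = 0]&\subseteq[\gamma = 0], \label{eq_R5}\\
&& T_k[\gamma = 1]&\subseteq[\delta = k]. \label{eq_R6}
\end{align}
These are relations of the permitted form. Indeed, $Sp\subseteq q$ stands for $V(e_{00}e_{00}^*\otimes p)\subseteq I\otimes q$, and $T_kp\subseteq q$ stands for $V(e_{k1}e_{k1}^*\otimes p)\subseteq I\otimes q$.

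\begin{lemma}\label{l_sound}
If infinitely many rows of $\tau$ contain a marked letter, then $\fr S_f$ has no solution.
\end{lemma}

\begin{proof}
Suppose that it has one, and let $\xi\in H$ be a unit vector with $K\xi = \|K\|\xi$. The projection $o$ commutes with $K$. If $(I-o)\xi\neq0$, then $U(e_{00}\otimes(I-o)\xi)$ is an eigenvector of $I\otimes K$ with eigenvalue $2^{1/2}\|K\|$, which is impossible. Thus $\xi\in o$.

For a binary word $w = k_1\cdots k_j$, write $T_w = T_{k_1}\cdots T_{k_j}$ and $\xi_{i,w} = S^iT_w\xi$. We claim that
\begin{equation}\label{eq_lab}
\xi_{i,w}\in[\alpha = \tau(i-1,j), \ \beta = \tau(i,j-1)], \quad \mbox{where } j = |w|.
\end{equation}
In particular, $\xi_{i,w}\in[f(\alpha,\beta) = \tau(i,j)]$. We use induction on $i+j$. If $i = 0$, the condition on $\alpha$ follows from $\xi\in o$ and (\ref{eq_R4}). If $i\geq1$, it follows from $\xi_{i,w} = S\xi_{i-1,w}$, the inductive hypothesis and (\ref{eq_R3}). The condition on $\beta$ follows in the same way: use (\ref{eq_R4}) if $w$ is empty, and use $\xi_{i,kv} = T_k\xi_{i,v}$ otherwise. This last identity holds because $S$ commutes with $T_k$.

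Let $v$ be any word. Choose $i$ and $j\geq|v|$ with $\tau(i,j)$ marked, and a word $v'$ of length $j - |v|$. Set $Q = S^iT_{v'}$. By (\ref{eq_lab}) and the definition of the allowed labels, $QT_v\xi\in[\gamma = 1]$. By (\ref{eq_R5}), the isometry $Q$ leaves $[\gamma = 0]$ invariant. Hence
$$\langle T_v\xi,\zeta\rangle = \langle QT_v\xi,Q\zeta\rangle = 0, \quad \zeta\in[\gamma = 0].$$
Thus $T_v\xi\in[\gamma = 1]$, and (\ref{eq_R6}) gives $T_{kv}\xi\in[\delta = k]$ for all $k$ and $v$.

It follows that $T_w\xi\perp T_{w'}\xi$ for distinct words $w,w'$ of equal length. Indeed, their common initial segment acts as an isometry and can be cancelled, after which the two vectors have different values of $\delta$. For each $j$, the eigenvalue $2^{-j/2}\|K\|$ of $K$ therefore has multiplicity at least $2^j$. This contradicts $\Tr(K^2) < \infty$.
\end{proof}

Let $\fr S_f'$ be the system obtained from $\fr S_f$ by allowing all labels.

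\begin{lemma}\label{l_compl}
For every $n\in\bb N$, the system $\fr S_f'$ has a solution in which $K$ is of trace class and
\begin{equation}\label{eq_mass}
\frac{\Tr([\gamma = 0]K^2)}{\Tr(K^2)} = \frac{2}{n+2}.
\end{equation}
If no row $j\geq n$ contains a marked letter, it is a solution of $\fr S_f$.
\end{lemma}

\begin{proof}
Let $H = \ell^2(\Omega)$, where
$$\Omega = \big\{(i,j,w) : i,j\geq0, \ w\in\{0,1\}^{\min(j,n)}\big\}.$$
Let $K$ be diagonal, with entry $2^{-(i+j)/2}$ at $(i,j,w)$. It is of trace class. Give the point $(i,j,w)$ the label with $\alpha = \tau(i-1,j)$ and $\beta = \tau(i,j-1)$, with $\gamma = 1$ precisely when $j < n$, and with $\delta$ the first letter of $w$ (or $0$ if $w$ is empty). The points with $j<n$ contribute $2n$ to $\Tr(K^2)$ and the others contribute $4$, which gives (\ref{eq_mass}).

Let $S$ and $T_k$ be the isometries induced by the injections
$$S(i,j,w) = (i+1,j,w), \qquad T_k(i,j,w) = \begin{cases}(i,j+1,kw) & \mbox{if } j < n,\\ (i,j+1,w) & \mbox{if } j\geq n.\end{cases}$$
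They have weight $2^{-1/2}$, and satisfy $ST_k = T_kS$ and (\ref{eq_R3})--(\ref{eq_R6}). Define $V$ by (\ref{eq_ST}), and let $P$ be the projection onto $VL$. Then (\ref{eq_R1}) and (\ref{eq_R2}) hold.

The range of $o$ is spanned by the basis vector at $(0,0,\emptyset)$. Every other point $\omega\in\Omega$ is the image of some $\omega'\in\Omega$ under one of $S$, $T_0$, $T_1$. Choose such a presentation, and set $U(e_{00}\otimes e_\omega) = v\otimes e_{\omega'}$, where $v$ is $e_{00}$, $e_{01}$ or $e_{10}$ according to the map that was chosen. The pair $(v,\omega')$ determines $\omega$, so $U$ extends to a partial isometry with $U^*U = d_U$. It has weight $2^{1/2}$.

A label that is not allowed in $\fr S_f$ can occur only at a point with $j\geq n$ and $\tau(i,j)$ marked. This gives the last statement.
\end{proof}

\begin{theorem}\label{th_main}
The set of games that have a perfect spatial strategy is $\Sigma_2^0$-complete. More precisely, it is in $\Sigma_2^0$, and there is a computable sequence of games $\cl G_e$ such that:
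\begin{itemize}
\item[(i)] $\cl G_e$ has a perfect strategy in $\cl C_{\rm qs}$ if and only if $R_e$ is finite;
\item[(ii)] no $\cl G_e$ has a perfect strategy in $\cl C_{\rm q}$;
\item[(iii)] every $\cl G_e$ has a perfect strategy in $\cl C_{\rm qa}$.
\end{itemize}
\end{theorem}

\begin{proof}
Membership in $\Sigma_2^0$ is Proposition \ref{p_up}. Let $f$ be obtained from $e$ by Lemma \ref{l_arr}, and set $\cl G_e = \cl G(\fr S_f)$. Part (i) follows from Theorem \ref{th_comp} and Lemmas \ref{l_sound} and \ref{l_compl}. Part (ii) follows as in Corollary \ref{c_inf}, since $V$ is an isometry of weight $2^{-1/2}$.

For (iii), note that $\cl G(\fr S_f)$ and $\cl G(\fr S_f')$ have the same questions and answers. A quadruple that loses in the former game but not in the latter involves an assignment with $\gamma = 0$. Take the perfect strategy for $\cl G(\fr S_f')$ constructed in Theorem \ref{th_comp} from the solution in Lemma \ref{l_compl}. By (\ref{eq_mass}), it loses $\cl G_e$ with probability at most $4/(n+2)$ on each pair of questions. As $n\to\infty$, these correlations have a cluster point in $\overline{\cl C_{\rm qs}} = \cl C_{\rm qa}$, and this cluster point is perfect.
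\end{proof}

\noindent{\bf Remarks. (i) } When $R_e$ is infinite, $\cl G_e$ has a perfect strategy in $\cl C_{\rm qa}$ and none in $\cl C_{\rm qs}$. The existence of such games is Slofstra's theorem \cite{slo1}, of which this is a different proof.

\smallskip

{\bf (ii) } Suppose that $n(\cl G)$ is an integer valued function such that every game $\cl G$ with a perfect spatial strategy has one whose largest squared Schmidt coefficient is at least $1/n(\cl G)$. Then this function is not computable, even with an oracle for the halting problem. Otherwise, by Proposition \ref{p_up}, that oracle would decide a $\Sigma_2^0$-complete set.

\section{Zero-error communication}\label{s_zero}

Let $G$ be the confusability graph of a classical channel, and write $v\simeq w$ if the vertices $v$ and $w$ are equal or adjacent. Suppose that the sender and the receiver share a pure state, whose marginal on the receiver's side is $\rho$. By \cite{clmw}, they can transmit one of $m$ messages without error in a single use of the channel if and only if there are positive operators $\rho_v^i$, $1\leq i\leq m$, such that
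\begin{equation}\label{eq_code}
\sum_v\rho_v^i = \rho, \qquad \rho_v^i\rho_w^j = 0 \ \mbox{ whenever } i\neq j \mbox{ and } v\simeq w.
\end{equation}
Here $\rho^i_v$ is the receiver's unnormalised state when the message is $i$ and the channel input is $v$. The criterion says that states which he must distinguish have orthogonal supports, and it is valid in any dimension. Let $\alpha_*(G)$ be the largest such $m$ when $\rho$ acts on a finite dimensional space, and $\alpha_*^\infty(G)$ the largest such $m$ when $\rho$ is an arbitrary density operator.

Given a game $\cl G$, let $G$ be the graph whose vertices are the pairs $(c,a)$, where $c\in X\cup Y$ and $a$ is an answer to $c$. Two distinct vertices are adjacent if they have the same question, or if together they form a losing quadruple. For related uses of graphs built from games, see \cite{cmss, man}.

\begin{proposition}\label{p_zero}
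Let $m = |X|+|Y|$ and let $\rho$ be an injective density operator on $H$. The following are equivalent:
\begin{itemize}
\item[(i)] the conditions (\ref{eq_code}) have a solution for $G$, $m$ and $\rho$;
\item[(ii)] $\cl G$ has a perfect strategy over $(H,\rho)$.
\end{itemize}
\end{proposition}

\begin{proof}
(ii)$\Rightarrow$(i) Denote the POVM's of both players by $(E_{c,a})_a$, and index the messages by the questions. Set $\rho^c_{(c,a)} = \rho^{1/2}E_{c,a}\rho^{1/2}$, and let all other $\rho^c_v$ be zero. Then (\ref{eq_code}) follows from (\ref{eq_perf}).

(i)$\Rightarrow$(ii) Let $\sigma_c^i = \sum_a\rho^i_{(c,a)}$, and let $s_c^i$ be its support projection. For fixed $c$, the $s_c^i$ are mutually orthogonal. Since $\sigma_c^i\leq\rho$,
$$m = \sum_{i,c}\Tr(\sigma_c^i)\leq\sum_{i,c}\Tr(s_c^i\rho)\leq m.$$
Equality in the second inequality gives $\sum_is_c^i = I$. Equality in the first gives $(\rho-\sigma_c^i)s_c^i = 0$. Hence $\sigma_c^i = \rho s_c^i$, and $\sigma_{c'}^is_c^i = 0$ for $c'\neq c$.

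Set $\rho_v = \sum_i\rho_v^i$. Then $\sum_a\rho_{(c,a)} = \rho$ for each $c$. Moreover, $\rho_v\rho_w = 0$ if $v$ and $w$ form a losing quadruple. Indeed, the terms $\rho_v^i\rho_w^j$ with $i\neq j$ vanish by (\ref{eq_code}), and those with $i = j$ vanish by the previous paragraph. Since $\rho_v\leq\rho$, we can write $\rho_v = \rho^{1/2}E_v\rho^{1/2}$ with $E_v$ positive and bounded. As $\rho$ is injective, each $(E_{(c,a)})_a$ is a POVM, and $E_v\rho E_w = 0$ on losing quadruples.
\end{proof}

\begin{corollary}\label{c_zero}
There exists a graph $G$ with $\alpha_*(G) < \alpha_*^\infty(G)$. Given a graph $G$ and an integer $m$, it is $\Sigma_2^0$-hard to decide whether $\alpha_*^\infty(G)\geq m$.
\end{corollary}

\begin{proof}
In (\ref{eq_code}), we may restrict to the support of $\rho$. The perfect strategies constructed in Corollary \ref{c_inf} and Theorem \ref{th_main} have $K$ of trace class, so they can be normalised to satisfy Proposition \ref{p_zero} (ii). Apply that proposition to the game of Corollary \ref{c_inf} for the first claim, and to the games $\cl G_e$ for the second.
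\end{proof}

\noindent{\bf Remark. } Corollary \ref{c_zero} concerns a single use of the channel. We do not know whether infinite dimensional entanglement can also increase the asymptotic zero-error capacity.

\end{document}
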